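\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ue}{\underline{\eta}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\tx}{\tilde{\mathbf{x}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Collisions of solitary water waves]{Stability of the collisions of solitary waves for the capillary-gravity water wave equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

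\begin{abstract}
We study collisions of small solitary waves for the two-dimensional water wave equations with strong surface tension. We prove that any finite number of such waves, moving in both directions, survive all their head-on and overtaking collisions. They keep their amplitudes up to a small relative error as long as the solution exists. The error is uniform in time, and no bound above the energy is assumed. The proof adapts the localized action and monotonicity method of Martel--Merle--Tsai and Miao--Tang--Xu. As a by-product, we justify the KdV approximation in the energy space.
\end{abstract}

\maketitle

\section{Introduction}

We consider an incompressible irrotational fluid in the domain $\Omega=\{(x,y):0<y<1+\eta(t,x)\}$, subject to gravity and surface tension. Depth, density and gravity equal one, and $\beta>0$ is the Bond number. The velocity is $u=(u_1,u_2)=\nabla\phi$, where $\phi$ is harmonic and $u_2=0$ on $y=0$. Let $\psi$ be the trace of $\phi$ on the free surface $\Gamma$, and let $f(p)=\sqrt{1+p^2}-1$. The water wave equations are
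\begin{equation}\label{WW}
\eta_t+q_x=0,\qquad \psi_t+\eta-\beta\K+\N=0,
\end{equation}
where
\[
q=\int_0^{1+\eta}u_1\,dy,\qquad \K=\partial_xf'(\eta_x),\qquad \N=\Big[\tfrac12(u_1^2-u_2^2)+\eta_xu_1u_2\Big]_{\Gamma}.
\]
They conserve the energy and the momentum
\[
H=\frac12\int_\Omega|u|^2+\int_\R\Big(\frac12\eta^2+\beta f(\eta_x)\Big),\qquad P=\int_\R\eta\psi_x .
\]
By a \emph{solution} we mean a solution of \eqref{WW} on an interval $\T\ni0$ with $(\eta,\psi_x)\in C(\T;H^4\times H^{5/2})$ and $1+\eta>0$. This regularity serves only to justify integrations by parts. For the local Cauchy theory we refer to \cite{ABZ,La}. It requires norms well above the energy, and global existence near a solitary wave is not known.

Put $b=\beta-\frac13$. Long waves of amplitude $\e^2$ and length $\e^{-1}$ are modelled by the KdV equation
\begin{equation}\label{KdV}
v_\tau+F(v)_X=0,\qquad F(v)=\tfrac34v^2-\tfrac b2v_{XX},
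\end{equation}
which conserves $M(v)=\int v^2$ and $E(v)=\frac12\int(bv_X^2+v^3)$. For $b>0$ it has the solitons
\[
Q_\omega(X+\omega\tau/2),\qquad Q_\omega(X)=-\omega\,\mathrm{sech}^2\big(\tfrac12\sqrt{\omega/b}\,X\big),\quad\omega>0 .
\]
For distinct $\omega_1,\dots,\omega_n$ it also has explicit \emph{multi-solitons} $v\in C(\R;\mathcal S(\R))$, which satisfy
\begin{equation}\label{multi}
\lim_{\tau\to\pm\infty}\Big\|v(\tau)-\sum_jQ_{\omega_j}(\cdot+\omega_j\tau/2-z_j^\pm)\Big\|_{H^1}=0
\end{equation}
for some $z_j^\pm\in\R$; see \cite{Miu,Ma}. We allow $n=0$. Thus the solitons of \eqref{KdV} emerge from their collisions unchanged. The question is whether this remains approximately true, for all later times, for \eqref{WW}. Earlier work approaches it from two sides.

The first concerns waves that do not meet. For $\beta>\frac13$, Amick and Kirchg\"assner \cite{AK} constructed solitary waves of \eqref{WW} whose leading term is $\e^2Q_\omega(\e x)$. Mielke \cite{Mi} and Buffoni \cite{Bu} proved that one small wave is stable as long as the solution exists and stays bounded in a norm stronger than the energy. See \cite{GLLWY} for a recent conditional result in three dimensions. Ming, Rousset and Tzvetkov \cite{MRT} constructed particular solutions which converge to a sum of receding waves as $t\to+\infty$.

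The second is the KdV approximation, justified by Craig \cite{Cr} for gravity waves, and by Schneider--Wayne \cite{SW} and Iguchi \cite{Ig} with surface tension. It describes collisions, but only for $|t|\le T\e^{-3}$ and for data controlled in high Sobolev norms. For numerical and experimental studies of collisions of gravity waves, see \cite{CGHHS}. Collisions have been controlled for all time in semilinear models, such as generalized KdV equations \cite{MM} and the Fermi--Pasta--Ulam lattice \cite{HW}. To our knowledge, there is no such result for the water wave equations.

We measure the distance from a solution to a pair $(\bar\eta,\bar q)$ of functions of $x$ by the energy of the difference,
\[
\D(t;\bar\eta,\bar q)^2=\int_\R\Big((\eta-\bar\eta)^2+f(\eta_x-\bar\eta_x)\Big)+\int_\Omega\Big((u_1-\bar q)^2+(u_2+y\bar q_x)^2\Big).
\]
Given two solutions $v^\pm$ of \eqref{KdV}, we set
\begin{equation}\label{ansatz}
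V^\pm=v^\pm\big(\e^3t,\e(\pm x-t)\big),\qquad\bar\eta=\e^2(V^++V^-),\qquad\bar q=\e^2(V^+-V^-),
\end{equation}
and $\D(t)=\D(t;\bar\eta(t),\bar q(t))$. The waves \eqref{ansatz} have size $\e^{3/2}$ in the energy space. Our first result is the KdV approximation at this regularity.

\begin{theorem}\label{thm:kdv}
Let $\beta>0$ and $T>0$, and let $v^\pm\in C([-T,T];\mathcal S(\R))$ solve \eqref{KdV}. There exist $C,\e_0>0$ such that, for $0<\e\le\e_0$, every solution of \eqref{WW} with $\D(0)\le\e^{3/2}$ satisfies
\[
\D(t)\le C\big(\D(0)+\e^{7/2}\big)\qquad\text{for }t\in\T,\ |t|\le T\e^{-3}.
\]
\end{theorem}

Now let $\beta>\frac13$, and let $v^\pm$ be multi-solitons containing $N\ge1$ solitons in total. The $j$-th soliton has a parameter $\omega_j$ and a direction $s_j=\pm1$, according as it belongs to $v^\pm$. We write $Q_j=Q_{\omega_j}$ and number the solitons so that, for small $\e$, the speeds $c_j=s_j(1-\e^2\omega_j/2)$ increase with $j$. For $\bx\in\R^N$, let
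\[
\eta_\bx(x)=\e^2\sum_jQ_j(\e(x-x_j)),\qquad q_\bx(x)=\e^2\sum_js_jQ_j(\e(x-x_j)).
\]
The main result is the following.

\begin{theorem}\label{thm:main}
Let $\beta>\frac13$ and let $v^\pm$ be as above. For every $\alpha>0$ there exist $T,\delta>0$ with the following property. If $0<\e\le\delta$ and a solution of \eqref{WW} satisfies $\D(0)\le\delta\e^{5/2}$, then for all $t\in\T$:
\begin{enumerate}
\item if $|t|\le T\e^{-3}$, then $\D(t)\le\alpha\e^{5/2}$;
\item if $|t|\ge T\e^{-3}$, there is $\bx=\bx(t)$ with $|x_j-c_jt|\le\alpha\e^2|t|$ for all $j$ and
\begin{equation}\label{concl}
\D(t;\eta_\bx,q_\bx)\le\alpha\e^{3/2},\qquad\int_\R f(\eta_x-\eta_\bx')\le\alpha^2\e^5 .
\end{equation}
\end{enumerate}
\end{theorem}

When all the waves move in the same direction, the perturbation may be a fixed fraction of their size.

\begin{theorem}\label{thm:one}
Assume in addition that $v^-=0$. For every $\alpha>0$ there exist $T,\delta>0$ with the following property. If $0<\e\le\delta$ and a solution of \eqref{WW} satisfies
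\[
\D(0)\le\delta\e^{3/2},\qquad H-P\le(E(v^+)+\delta)\e^5,
\]
then $\D(t)\le\alpha\e^{3/2}$ for $t\in\T$ with $|t|\le T\e^{-3}$, and conclusion $(2)$ of Theorem \ref{thm:main} holds.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item About the conclusion. By \eqref{sup} below, \eqref{concl} gives $\|\eta-\eta_\bx\|_\infty\le C\alpha\e^2$. Hence the same $N$ waves are present at all times before and after the collisions, in reversed order. We make no claim on asymptotic stability or on the exact size of the radiation.

\item About the lifespan. We do not prove that $\T=\R$. The estimates hold as long as the solution exists, and the constants depend neither on $\T$ nor on any higher norm. In particular, the slope and the curvature may become arbitrarily large. For smooth long-wave data, $\T$ contains the collisions by \cite{SW}.

\item About the data. The choice $(\eta,\psi_x)=(\bar\eta,\bar q)$ at $t=0$ gives $\D(0)\le C\e^{7/2}$. Indeed, $\phi-\psi-\frac12((1+\eta)^2-y^2)\psi_{xx}$ vanishes on $\Gamma$, satisfies the Neumann condition on $y=0$, and has Laplacian $O(\e^{9/2})$ in $L^2$.

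\item About the method. After the collisions we follow the scheme of Martel, Merle and Tsai \cite{MMT1,MMT2}, in the form used by Miao, Tang and Xu \cite{MTX} for the derivative Schr\"odinger equation. One weights the momentum near each wave by its speed, and proves almost monotonicity along lines that separate the waves. This controls both the remainder and the parameter of each wave. See also \cite{BGS}. Joining such an argument to an approximate solution in the collision region is the strategy of \cite{MM,HW}.

The flux of $\eta\psi_x$ was computed by Alazard, Ifrim and Tataru \cite{AIT}, who proved a Morawetz inequality at low Bond number under a higher-order smallness condition. Related multiplier identities appear in \cite{Al}. Section \ref{s:kdv} uses the relative energy method \cite{Da}, which was applied to viscous flows with surface tension in \cite{FH}. The use of $H-P$ as a KdV energy is familiar from \cite{CR}. The new ingredients are the corrected momentum \eqref{Ij}, and estimates for it that are uniform in $\e$ and involve only the energy.
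\end{enumerate}
\end{remark}

Section \ref{s:pre} collects some identities, a Lipschitz approximation of the free surface, and the coercivity property of the KdV soliton. Theorem \ref{thm:kdv} is proved in Section \ref{s:kdv}. In Section \ref{s:dec} we introduce the localized action and expand it around the sum of the waves. Section \ref{s:mono} contains the monotonicity formula. In Section \ref{s:stab} we prove Theorems \ref{thm:main} and \ref{thm:one} by a continuity argument.

Throughout, $\|\cdot\|$ is the $L^2$ norm on $\R$ or on $\Omega$, and $\nabla^\perp=(\partial_y,-\partial_x)$. An integral without a domain is over $\R$. The symmetry
\[
(\eta,\psi)(t,x)\mapsto(\eta,-\psi)(-t,-x),\qquad v^\pm(\tau,X)\mapsto v^\pm(-\tau,-X)
\]
preserves all the hypotheses, so we consider only $t\ge0$.

\section{Basic properties of the energy space and of the solitons}\label{s:pre}

\subsection{Integral identities}
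A superscript $\Gamma$ denotes the trace on the free surface.

\begin{lemma}
Let $\Theta,\Pi\in H^1(\Omega)$, $Y\in W^{1,\infty}(\Omega)$ and $m\in W^{1,\infty}(\R)$. Assume that $\Theta=Y=0$ on $y=0$ and that $\Pi^\Gamma=0$. Then
\begin{gather}
\int\Theta^\Gamma\psi_x=\int_\Omega u\cdot\nabla^\perp\Theta,\qquad\int_\Omega u\cdot\nabla\Pi=0,\label{id1}\\
\int Y^\Gamma\N=\int_\Omega\Big(\tfrac12Y_y(u_1^2-u_2^2)-Y_xu_1u_2\Big),\label{id2}\\
\int m(\eta_t\psi_x+\eta_x\N)=\frac12\int_\Omega m_x(u_1^2-u_2^2).\label{id3}
\end{gather}
\end{lemma}

\begin{proof}
The four fields
\[
(-u_2,u_1),\quad u,\quad\big(-u_1u_2,\tfrac12(u_1^2-u_2^2)\big),\quad\big(\tfrac12(u_1^2-u_2^2),u_1u_2\big)
\]
are divergence free. On $\Gamma$, their scalar products with $\mathbf n=(-\eta_x,1)$ are $\psi_x$, $\eta_t$, $\N$ and $\eta_t\psi_x+\eta_x\N$. The second and the fourth are tangent to the bottom. Multiply them by $\Theta$, $\Pi$, $Y$ and $m$ respectively, and apply the divergence theorem.
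\end{proof}

If $|\eta|\le\frac12$, the choice $\Theta=h(x)\min(1,2y)$ gives
\begin{equation}\label{trace}
\Big|\int h\psi_x\Big|\le C\|h\|_{H^1}\|u\| .
\end{equation}
The function $f(p)$ is comparable to $\min(p^2,|p|)$, so $f(p+p')\le C(f(p)+f(p'))$. Splitting $\|\zeta\|_\infty^2\le\int|\zeta\zeta_x|$ according to whether $|\zeta_x|\le1$, we also obtain
\begin{equation}\label{sup}
\|\zeta\|_\infty\le C\big(\|\zeta\|^{1/2}B^{1/4}+B\big),\qquad B=\int f(\zeta_x).
\end{equation}

\subsection{Lipschitz minorant of the free surface}
The energy does not control the slope. For $0<\lambda\le1$ we therefore use the classical envelope
\[
\ue(x)=\min_{x'}\big(\eta(x')+\lambda|x-x'|\big),
\]
together with
\[
\rho=\eta-\ue\ge0,\qquad Z=\{\rho>0\},\qquad\E=\int\big(f(\eta_x)-f(\ue_x)\big).
\]
The function $\ue$ is $\lambda$-Lipschitz, $\|\ue\|_\infty\le\|\eta\|_\infty$, and the minimum is attained at a point with $\lambda|x-x'|\le2\|\eta\|_\infty$.

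\begin{lemma}\label{lem:min}
\begin{enumerate}
\item On each component $J$ of $Z$ we have $|\ue_x|=\lambda$ a.e., $\lambda|J|\le\int_J|\eta_x|$ and $\lambda|J|\le4\|\eta\|_\infty$.
\item We have $\E\ge0$, $\ \lambda^2|Z|\le\|\ue_x\|^2\le C\int f(\eta_x)$ and $\int\rho\le2\|\eta\|_\infty|Z|$.
\item If $\bar\eta\in H^1$ and $|\bar\eta_x|\le\lambda/2$, then $\int f(\eta_x-\bar\eta_x)$ and $\E+\|\ue_x-\bar\eta_x\|^2$ are comparable, with absolute constants.
\end{enumerate}
\end{lemma}

\begin{proof}
A minimizing point $x'$ satisfies $\ue(x')=\eta(x')$, so it lies outside $Z$. Hence the components are bounded, and on $J=(x_1,x_2)$ we have
\[
\ue(x)=\min\big(\eta(x_1)+\lambda(x-x_1),\ \eta(x_2)+\lambda(x_2-x)\big).
\]
The graph of $\eta$ lies above this tent and has the same endpoints. This gives (1). By Jensen's inequality, $\int_Jf(\eta_x)\ge|J|f(\lambda)=\int_Jf(\ue_x)$. Outside $Z$ we have $\eta_x=\ue_x$ a.e., and (2) follows.

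In (3), the contributions of $\R\setminus Z$ are clearly comparable. On $Z$, the integral $\int_Z|\ue_x-\bar\eta_x|^2$ is comparable to $\lambda^2|Z|$. Thus it suffices to compare $\int_Zf(\eta_x-\bar\eta_x)$ with $\int_Zf(\eta_x)=\E+f(\lambda)|Z|$. Each is bounded by a constant times the other plus $C\lambda^2|Z|$. Both are at least $\lambda^2|Z|/10$, by Jensen's inequality and $\int_J|\eta_x-\bar\eta_x|\ge\lambda|J|/2$.
\end{proof}

When $|\eta|\le\frac12$, we extend $\eta$ to $\Omega$ by
\[
\theta=\frac{y\ue}{1+\ue}\quad\text{for }y\le1+\ue,\qquad\theta=y-1\quad\text{for }y\ge1+\ue .
\]
Then $\theta\in H^1(\Omega)$, $\theta^\Gamma=\eta$, $\theta=0$ on $y=0$, and
\begin{equation}\label{theta}
\int_0^{1+\eta}\theta_y^2\,dy=\frac{\ue^2}{1+\ue}+\rho,\qquad\int_0^{1+\eta}\theta_x^2\,dy=\frac{\ue_x^2}{3(1+\ue)} .
\end{equation}

\subsection{Coercivity around a soliton}
Let $b>0$, $S_j=E+\frac{\omega_j}2M$ and $\mathrm{dist}_j(h)=\inf_X\|h-Q_j(\cdot-X)\|_{H^1}$. The soliton $Q_j$ is a critical point of $S_j$. Weinstein \cite{We} proved that its Hessian $-b\partial_X^2+\omega_j+3Q_j$ is coercive in $H^1$ on $\{Q_j,Q_j'\}^\perp$.

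If $\mathrm{dist}_j(h)$ is small, a translate of $h$ has the form $Q_j+g$ with $g$ small and $g\perp Q_j'$. Moreover $2\int gQ_j=M(h)-M(Q_j)-\|g\|^2$. Taylor's formula therefore gives, for some $\kappa>0$,
\begin{equation}\label{wein}
S_j(h)-S_j(Q_j)\ge\kappa\,\mathrm{dist}_j(h)^2-C\big(M(h)-M(Q_j)\big)^2 .
\end{equation}

\section{The KdV approximation in the energy space}\label{s:kdv}

We prove a slightly more general statement, which will be used again in Section \ref{s:stab}.

\begin{proposition}\label{prop:kdv}
Let $\beta>0$ and $s_1,\dots,s_n\in\{\pm1\}$. Let $v_1,\dots,v_n$ be solutions of \eqref{KdV} on $[0,T]$, bounded in every $H^k$. Put $V_i=v_i(\e^3t,\e(s_ix-t))$ and
\[
\bar\eta=\e^2\sum_iV_i,\qquad\bar q=\e^2\sum_is_iV_i,\qquad\mathcal J=\e^4\sum_{i\ne k}\int_0^{T\e^{-3}}\|V_i\,\partial_xV_k\|\,dt .
\]
There exist $C,\e_0>0$, depending only on $\beta,T,n$ and the $H^k$ bounds, with the following property. If $\e\le\e_0$ and $\D(t)=\D(t;\bar\eta(t),\bar q(t))$ satisfies $\D(0)\le\e^{3/2}$, then
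\[
\D(t)\le C\big(\D(0)+\e^{7/2}+\mathcal J\big)\qquad\text{for }t\in\T\cap[0,T\e^{-3}].
\]
\end{proposition}

For the profiles \eqref{ansatz} we have $\|V^\pm\partial_xV^\mp\|\le C\e^{1/2}(1+\e t)^{-2}$, so that $\mathcal J\le C\e^{7/2}$.  Thus Theorem \ref{thm:kdv} follows from the proposition.

\begin{proof}
The hypothesis and \eqref{sup} give $H\le C\e^3$. Hence $\|\eta(t)\|_\infty\le C\e^{3/2}\le\frac12$ for all $t\in\T$.

\smallskip\noindent\textbf{Step 1: The approximate flow.}
For functions on $\R\times[0,2]$, we write $\OO(\e^l)$ if $\partial_t^i\partial_x^j\partial_y^k$ of the function is $O(\e^{l+i+j})$ in $L^\infty$ and $O(\e^{l+i+j-1/2})$ in $L^2$. Let
\[
q^*=\bar q+\e^4\sum_is_iF(v_i)\big(\e^3t,\e(s_ix-t)\big).
\]
By \eqref{KdV}, $\bar\eta_t+q^*_x=0$. Define
\begin{gather*}
U=\nabla^\perp\Big(\frac{yq^*}{1+\bar\eta}+\frac y6\big((1+\bar\eta)^2-y^2\big)q^*_{xx}\Big),\\
\pi=\int_y^{1+\bar\eta}(\partial_tU_2+U\cdot\nabla U_2)\,dy',\qquad\bar p=\bar\eta-\beta\bar\K+\pi,
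\end{gather*}
where $\bar\K=\partial_xf'(\bar\eta_x)$. Then $\operatorname{div}U=0$ and $U_2=0$ on $y=0$. The stream function equals $q^*$ on $y=1+\bar\eta$, so $\bar\eta_t=U_2-\bar\eta_xU_1$ there. Moreover,
\begin{gather*}
U_1=q^*-\bar\eta\bar q+\Big(\frac16-\frac{y^2}2\Big)\bar q_{xx}+\OO(\e^6),\qquad U_2=-y\bar q_x+\OO(\e^5),\\
\pi=\frac{y^2-1}2\,\bar q_{xt}+\OO(\e^6).
\end{gather*}
It follows that $U_t+U\cdot\nabla U+\nabla\bar p=(\mathfrak r,0)$, with
\[
\mathfrak r=q_t^*+\bar\eta_x-(\bar\eta\bar q)_t+\bar q\bar q_x-\beta\bar\eta_{xxx}-\tfrac13\bar q_{xxt}+\OO(\e^7).
\]
Up to $\OO(\e^7)$, the terms that contain only $v_i$ add up to
\[
s_i\e^5\big(-2F(v_i)_X+3v_i\partial_Xv_i-b\,\partial_X^3v_i\big)=0 .
\]
The remaining terms are bounded multiples of $\e^4V_i\partial_xV_k$ with $i\neq k$. Therefore
\begin{equation}\label{res}
\int_0^{T\e^{-3}}\|\mathfrak r\|_{L^2(\R\times[0,2])}\,dt\le C(\e^{7/2}+\mathcal J).
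\end{equation}

\noindent\textbf{Step 2: The relative kinetic energy.}
Let $\zeta=\eta-\bar\eta$, $\tilde u=u-U$ and $\mathcal Z=\int(\zeta^2+f(\zeta_x))$. With $p=-\phi_t-\frac12|u|^2$, we have $u_t+u\cdot\nabla u+\nabla p=0$ and $p^\Gamma=\eta-\beta\K$. The transport theorem gives
\begin{equation}\label{rel}
\frac d{dt}\frac12\int_\Omega|\tilde u|^2+\int(p-\bar p)^\Gamma\,\tilde u^\Gamma\cdot\mathbf n=-\int_\Omega\big((\tilde u\cdot\nabla U)\cdot\tilde u+\mathfrak r\,\tilde u_1\big),
\end{equation}
where $|\nabla U|\le C\e^3$. The two kinematic conditions yield
\[
\tilde u^\Gamma\cdot\mathbf n=\zeta_t+U_1^\Gamma\zeta_x+W,\qquad W=\big[\bar\eta_xU_1-U_2\big]_{y=1+\bar\eta}^{y=1+\eta},
\]
with $|W|\le C\e^3|\zeta|$ and $|W_x|\le C\e^3(|\zeta|+|\zeta_x|)$. Also
\[
(p-\bar p)^\Gamma=g(t,x,\zeta)-\beta(\K-\bar\K),\qquad g(t,x,s)=s-\pi(t,x,1+\bar\eta+s).
\]
Here $g(t,x,0)=0$, $g_s=1+O(\e^4)$ and $|g_t|+|g_x|\le C\e^5|s|$.

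\smallskip\noindent\textbf{Step 3: The boundary terms.}
Let $G=\int_0^\zeta g\,ds$, which is comparable to $\zeta^2$. Since
\[
\int gU_1^\Gamma\zeta_x=-\int\!\!\int_0^\zeta\partial_x\big[g(t,x,s)U_1(t,x,1+\bar\eta+s)\big]\,ds\,dx=O(\e^3\mathcal Z),
\]
we have
\begin{equation}\label{grav}
\int g\,\tilde u^\Gamma\cdot\mathbf n=\frac d{dt}\int G+O(\e^3\mathcal Z).
\end{equation}
For the capillary term, put $\mathcal A=f'(\eta_x)-f'(\bar\eta_x)$ and
\begin{gather*}
\mathcal B=f(\eta_x)-f(\bar\eta_x)-f'(\bar\eta_x)\zeta_x,\qquad\mathcal C=\mathcal A-f''(\bar\eta_x)\zeta_x,\\
\mathcal B^*=\mathcal A\zeta_x-\mathcal B=f(\bar\eta_x)-f(\eta_x)+f'(\eta_x)\zeta_x .
\end{gather*}
Then $\mathcal B$ is comparable to $f(\zeta_x)$, $|\mathcal C|\le Cf(\zeta_x)$ and $|\mathcal A|\le C\min(1,|\zeta_x|)$. Since $pf'(p)-f(p)$ is bounded, we also have $|\mathcal B^*|\le C\min(1,\zeta_x^2)$. Differentiation gives
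\[
\mathcal B_t=\mathcal A\zeta_{xt}+\mathcal C\bar\eta_{xt},\qquad\mathcal A_x\zeta_x=\mathcal B^*_x+\mathcal C\bar\eta_{xx}.
\]
As $\K-\bar\K=\mathcal A_x$ and $|\partial_xU_1^\Gamma|\le C\e^3(1+|\zeta_x|)$, we obtain
\begin{align}
-\int(\K-\bar\K)\,\tilde u^\Gamma\cdot\mathbf n
&=\frac d{dt}\int\mathcal B+\int\Big(\mathcal B^*\partial_xU_1^\Gamma-\mathcal C(\bar\eta_{xt}+U_1^\Gamma\bar\eta_{xx})+\mathcal AW_x\Big)\notag\\
&=\frac d{dt}\int\mathcal B+O(\e^3\mathcal Z).\label{cap}
\end{align}

\noindent\textbf{Step 4: Conclusion.}
By \eqref{rel}--\eqref{cap}, the quantity $\mathcal R=\frac12\|\tilde u\|^2+\int(G+\beta\mathcal B)$ satisfies
\[
\mathcal R'\le C\e^3\mathcal R+C\|\mathfrak r\|\mathcal R^{1/2}.
\]
Since $\|U-(\bar q,-y\bar q_x)\|\le C\e^{7/2}$, the quantities $\mathcal R^{1/2}+\e^{7/2}$ and $\D+\e^{7/2}$ are comparable. Gronwall's lemma and \eqref{res} complete the proof.
\end{proof}

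\section{Decomposition of the solution around the sum of the waves}\label{s:dec}

From now on $\beta>\frac13$, and the solution satisfies the hypotheses of Theorem \ref{thm:main} or of Theorem \ref{thm:one}. In both cases $H\le C\e^3$. We consider times $t\ge t_0=T\e^{-3}$.

We shall fix a small $\alpha_0\in(0,1)$, then take $T$ large, and then take $\delta$ small. Constants $C,\kappa>0$ depend only on $\beta$ and $v^\pm$, while $C_T$ may also depend on $T$. We write $o(1)$ for a quantity that tends to zero when first $\delta\to0$ and then $T\to\infty$, uniformly in $\e\le\delta$, in $t$ and in the solution. We write $o(\e^l)$ for $\e^lo(1)$.

\subsection{The localized action functional}
Let $g_j=c_j-c_{j-1}$ for $2\le j\le N$. Fix $\gamma>0$ and $\nu\in(0,\frac18)$, independent of $\e$, such that
\begin{equation}\label{nu}
g_j\ge\gamma\e^2,\qquad1-|c_j|\ge\gamma\e^2,\qquad\beta(1-\nu)>\frac1{3(1-4\nu)} .
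\end{equation}
Let $m$ be smooth, with $m=0$ on $(-\infty,-1]$ and $m=1$ on $[1,\infty)$, and such that $m'$ is the square of a smooth nonnegative function. For $2\le j\le N$, set
\[
\sigma_j=\frac{c_{j-1}+c_j}2,\qquad\ell_j=\frac{g_jt}{10},\qquad m_j=m\Big(\frac{x-\sigma_jt}{\ell_j}\Big),\qquad w_j=\partial_xm_j .
\]
Put also $m_1=1$, $m_{N+1}=0$ and $L=\gamma\e^2t/10$. Then $\ell_j\ge L\ge\gamma T/(10\e)\ge1/\e$.

With $\Lambda=(1-\frac13\partial_x^2)^{-1}$ and $\xi=\Lambda\eta$, we define the corrected momentum to the right of the line $x=\sigma_jt$ by
\begin{equation}\label{Ij}
I_j=\int m_j\eta\psi_x+\frac{1-\nu}3\int w_j\xi_x\psi_x .
\end{equation}
Thus $I_1=P$ and $I_{N+1}=0$. The momentum of the $j$-th wave is $P_j=I_j-I_{j+1}$, and the localized action is
\begin{equation}\label{F}
\F=H-\sum_{j=1}^Nc_jP_j=H-c_1P-\sum_{j=2}^Ng_jI_j .
\end{equation}
The local speed $c=c_1+\sum_{j\ge2}g_jm_j$ satisfies $|c|\le1-\gamma\e^2$ and $|c_x|\le C/t$. Finally, let $S=\sum_jS_j(Q_j)$ and
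\[
d(t,\bx)^2=\e^{-3}\|\eta-\eta_\bx\|^2+\e^{-5}\int f(\eta_x-\eta_\bx').
\]
We call a time $t\ge t_0$ \emph{admissible} if there is $\bx$ such that
\begin{gather}
|x_j-c_jt|\le L\quad(1\le j\le N),\qquad d(t,\bx)\le\alpha_0,\label{B1}\\
\F(t)\le(S+1)\e^5.\label{B2}
\end{gather}

Assume \eqref{B1}. Every $x_k$ is then at distance at least $4\ell_j$ from $\sigma_jt$. Hence $m_j-m_{j+1}=1$ and $c=c_j$ on $\{|x-x_j|\le2L\}$. By \eqref{sup}, $\|\eta-\eta_\bx\|_\infty\le C\alpha_0\e^2$, and
\begin{equation}\label{size}
\|\eta\|_\infty\le C\e^2,\qquad\|\eta\|+\|u\|\le C\e^{3/2},\qquad\int f(\eta_x)\le C\e^5 .
\end{equation}

We use the minorant $\ue$ with $\lambda=\e^{1/2}$, and write $[h]=\|\min(1,|k|)\hat h(k)\|$. From \eqref{size} and Lemma \ref{lem:min} we get
\begin{equation}\label{size2}
\|\ue_x\|\le C\e^{5/2},\qquad|Z|\le C\e^4,\qquad\int\rho\le C\e^6,\qquad\|\rho\|\le C\e^4 .
\end{equation}
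Since $[\eta]\le C(\|\ue_x\|+\|\rho\|)$, it follows that
\begin{equation}\label{size3}
\|\xi_x\|_{H^1}\le C[\eta]\le C\e^{5/2},\qquad\|\nabla^\perp\theta-(\ue,-y\ue_x)\|\le C\e^3,\qquad\|\theta\|\le C\e^{3/2}.
\end{equation}

\subsection{Expansion and coercivity}

\begin{lemma}\label{lem:exp}
Assume \eqref{size}. Then
\begin{multline}\label{exp}
\F=\frac12\|u-c\nabla^\perp\theta\|^2+\beta\E\\
+\frac12\int\Big((1-c^2)\ue^2+c^2\ue^3+\Big(\beta-\frac{c^2}3\Big)\ue_x^2\Big)+O(\e^6),
\end{multline}
and the same formula with $c\equiv1$ holds for $H-P$. If \eqref{B2} also holds, then
\begin{gather}
\|u_1-c\ue\|+\|u_2\|+[q]\le C\e^{5/2},\label{good}\\
P_j=\int(m_j-m_{j+1})\,c\,\ue^2+O(\e^4).\label{Pj}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{trace} and \eqref{size3}, the second term of $I_j$ is $O(\e^4/\ell_j)$. Its contribution to $\F$ is thus $O(\e^4/t)$. By \eqref{id1} with $\Theta=c\theta$,
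\[
\int c\eta\psi_x=\int_\Omega c\,u\cdot\nabla^\perp\theta+O(\e^3/t).
\]
Since $t\ge\e^{-3}$, completing the square gives
\[
\F=\frac12\|u-c\nabla^\perp\theta\|^2-\frac12\int_\Omega c^2|\nabla\theta|^2+\int\Big(\frac12\eta^2+\beta f(\eta_x)\Big)+O(\e^6).
\]
Now insert \eqref{theta} and expand $(1+\ue)^{-1}$. Using \eqref{size2} and $f(\ue_x)=\frac12\ue_x^2(1+O(\e))$, we obtain \eqref{exp}.

We have $|\int c^2\ue^3|\le C\e^5$, and the other main terms of \eqref{exp} are nonnegative. Hence \eqref{B2} implies $\|u-c\nabla^\perp\theta\|\le C\e^{5/2}$. With \eqref{size3}, this bounds $u_1-c\ue$ and $u_2$. Integrating in $y$ gives $\|q-c\ue\|\le C\e^{5/2}$. Since $\|(c\ue)_x\|\le C\e^{5/2}$, we get \eqref{good}. Finally, \eqref{Pj} follows from \eqref{id1} with $\Theta=(m_j-m_{j+1})\theta$ and from $L\ge1/\e$.
\end{proof}

\begin{lemma}\label{lem:coer}
Let $\alpha_0$ be small, and let $t$ be admissible with positions $\bx$. Put $\mu_j=\e^{-3}s_jP_j-M(Q_j)$. Then $|\mu_j|\le Cd(t,\bx)+o(1)$. Moreover, there is $\tx$ with $|\tilde x_j-x_j|\le1/\e$ such that
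\begin{gather}
\kappa\,d(t,\tx)^2\le\e^{-5}\F-S+C\sum_j\mu_j^2+o(1),\label{coer}\\
\D(t;\eta_{\tx},q_{\tx})\le C\e^{3/2}\big(d(t,\tx)+o(1)\big).\label{Dd}
\end{gather}
\end{lemma}

\begin{proof}
Let $v(X)=\e^{-2}\ue(X/\e)$ and $X_j=\e x_j$. By Lemma \ref{lem:min}(3),
\[
\Big\|v-\sum_jQ_j(\cdot-X_j)\Big\|_{H^1}\le Cd(t,\bx)+o(1).
\]
Together with \eqref{Pj}, this gives the bound on $\mu_j$.

Choose smooth functions $0\le\chi_j\le1$, $0\le j\le N$, with $\sum_j\chi_j^2=1$ and $|\chi_j'|\le C/(\e L)=o(1)$. For $j\ge1$, we take $\chi_j$ equal to one on $\{|X-X_j|\le\e L\}$ and supported in $\{|X-X_j|\le2\e L\}$. The integral term in \eqref{exp} equals $\e^5$ times
\[
\mathcal I=\frac12\sum_{j=0}^N\int\chi_j^2\Big(\frac{1-c^2}{\e^2}v^2+c^2v^3+\Big(\beta-\frac{c^2}3\Big)v_X^2\Big)\,dX .
\]
On the support of $\chi_j$, $j\ge1$, the three coefficients are $\omega_j$, $1$ and $b$ up to $O(\e^2)$. There we also have $0\le\chi_j^2-\chi_j^3\le\chi_0^2$. On the support of $\chi_0$, the first coefficient is at least $\gamma$, the third is at least $b$, and $|v|\le C\alpha_0+o(1)$. For small $\alpha_0$ we deduce
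\[
\mathcal I\ge\sum_{j\ge1}S_j(\chi_jv)+\kappa\|\chi_0v\|_{H^1}^2-o(1).
\]
By \eqref{Pj},
\[
|M(\chi_jv)-M(Q_j)|\le|\mu_j|+C\|\chi_0v\|^2+o(1).
\]
Apply \eqref{wein} to $\chi_jv$, and absorb $\|\chi_0v\|^4$ using $\|\chi_0v\|\le C\alpha_0+o(1)$. We obtain
\[
\kappa\Big(\sum_{j\ge1}\mathrm{dist}_j(\chi_jv)^2+\|\chi_0v\|_{H^1}^2+\e^{-5}\E\Big)\le\e^{-5}\F-S+C\sum_j\mu_j^2+o(1).
\]

Let $\e\tilde x_j$ realize $\mathrm{dist}_j(\chi_jv)$. Both $Q_j(\cdot-\e\tilde x_j)$ and $Q_j(\cdot-X_j)$ are within $C\alpha_0+o(1)$ of $\chi_jv$, so $\e|\tilde x_j-x_j|\le1$. Writing $v=\sum_{j\geq0}\chi_j(\chi_jv)$ and using Lemma \ref{lem:min}(3) again, we get \eqref{coer}. Lastly, \eqref{Dd} follows from \eqref{good}, from $\|q_{\tx}'\|\le C\e^{5/2}$ and from $\|c\eta_{\tx}-q_{\tx}\|=o(\e^{3/2})$.
\end{proof}

\section{Monotonicity formula for the water wave equations}\label{s:mono}

For $\beta>\frac13$, linear waves travel faster than the lines $x=\sigma_jt$, so they should increase $I_j$. However, the flux of $\eta\psi_x$ has no sign, and the available margin is only of order $\e^2$. The correction in \eqref{Ij} makes the flux dominate the energy density with enough accuracy. The parameter $\nu$ retains control of steep parts of the surface.

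\begin{proposition}\label{prop:mono}
Let $\alpha_0$ be small, $T$ large and $\delta$ small. At every admissible time,
\[
\frac{dI_j}{dt}\ge-C\frac{\e^4}{\ell_j^2},\qquad2\le j\le N .
\]
\end{proposition}

\begin{proof}
We drop the index $j$. We write $\vartheta=1-\nu$, $r=\Lambda q$ and $A_i=\int_\Omega wu_i^2$, and denote by $\mathrm{Err}$ any quantity bounded by $C\e^4\ell^{-2}$. We shall use $|\partial_x^nw|\le C\ell^{-n-1}$, $\ell\ge1/\e$, and the bounds \eqref{size}--\eqref{size3} and \eqref{good}.

On $\{|x-\sigma t|\le2\ell\}$ we have $|\eta|\le a$, where $a=C\alpha_0\e^2$. The kernel of $\Lambda$ is $\frac{\sqrt3}2e^{-\sqrt3|x|}$, and $\xi_{xx}=3(\xi-\eta)$. Therefore
\begin{equation}\label{loc}
|\ue|\le a,\qquad|\xi|+|\xi_x|+|\xi_{xx}|\le Ca\qquad\text{on }\operatorname{supp}w .
\end{equation}

Put $f_0(p)=pf'(p)-f(p)=1-(1+p^2)^{-1/2}$, so that $\eta_x\K=\partial_xf_0(\eta_x)$. Put also
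\[
h=w\eta+\frac\vartheta3(w\xi_x)_x=\nu w\eta+h_1,\qquad h_1=\vartheta w\xi+\frac\vartheta3w_x\xi_x .
\]
We differentiate \eqref{Ij} using \eqref{WW}, \eqref{id3} and $\xi_{xt}=3(q-r)$. This gives $dI/dt=\mathrm{Kin}+\mathrm{Pot}+\mathrm{Tr}$, where
\begin{align*}
\mathrm{Kin}&=\frac12(A_1-A_2)+\vartheta\int w(q-r)\psi_x+\int h\N,\\
\mathrm{Pot}&=\int h(\eta-\beta\K)-\frac12\int w\eta^2+\beta\int wf_0(\eta_x),\\
\mathrm{Tr}&=\int m_t\eta\psi_x+\frac\vartheta3\int w_t\xi_x\psi_x .
\end{align*}

\emph{Estimate of $\mathrm{Kin}$.}
Let $\Psi=\int_0^yu_1\,dy'$, so that $\nabla^\perp\Psi=u$ and $\Psi^\Gamma=q$. By \eqref{id1} with $\Theta=w\Psi$,
\begin{equation}\label{k1}
\int wq\psi_x=A_1+A_2+\mathrm{Err}.
\end{equation}

Next let $y_0=1-a$. For $0\le y\le y_0$, define $R$ and $\Pi$ through their Fourier transforms in $x$,
\[
\hat R=\frac{\sinh ky}{\sinh ky_0}\,\hat r,\qquad\hat\Pi=\frac{\cosh ky-\cosh ky_0}{i\sinh ky_0}\,\hat r .
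\]
For $y\ge y_0$, set $R=r$ and $\Pi=0$. Then $\|R\|\le C\e^{3/2}$ and $\|\Pi\|\le C[q]\le C\e^{5/2}$. The field $\nabla^\perp R-\nabla\Pi$ equals $(0,-r_x)$ for $y>y_0$. For $y<y_0$ it equals $(\Xi q,0)$, where $\Xi$ is the Fourier multiplier
\[
\Xi(k)=\frac{k\coth(ky_0)}{1+k^2/3},\qquad0<\Xi(k)\le\frac1{y_0}.
\]
The upper bound comes from $s\coth s\le1+s^2/3$. Over $\operatorname{supp}w$ the surface lies above $y_0$, so \eqref{id1} applies to $wR$ and $w\Pi$. With $q_0=\int_0^{y_0}u_1\,dy$, it gives
\begin{equation}\label{k2}
\int wr\psi_x=\int wq_0\,\Xi q-\int_{\Omega\cap\{y>y_0\}}wu_2r_x-\int_\Omega w_x(u_2R+u_1\Pi).
\end{equation}
The last integral is $\mathrm{Err}$.

Let $\chi=\sqrt w$, so that $\int|k|^n|\hat\chi|\,dk\le C\ell^{-n-1/2}$. The symbol $\Xi$ is even and has bounded first and second derivatives. Hence
\[
|\Xi(k)-\Xi(k')|\le C|k-k'|\big(|k-k'|+\min(1,|k'|)\big).
\]
By Young's inequality,
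\[
\|\chi\Xi q-\Xi(\chi q)\|\le C\big(\ell^{-5/2}\|q\|+\ell^{-3/2}[q]\big)\le C\ell^{-3/2}\e^{5/2}.
\]
Since $\|\chi q_0\|^2\le y_0A_1$ and $\|\chi q\|^2\le(1+a)A_1$, we obtain
\[
\int wq_0\,\Xi q\le(1+Ca)A_1+\mathrm{Err}.
\]
The symbol of $\partial_x\Lambda$ is bounded and Lipschitz, so in the same way $\|\chi r_x\|\le C\|\chi q\|+C\ell^{-3/2}\e^{3/2}$. The layer $y>y_0$ has thickness at most $2a$ over $\operatorname{supp}w$. Therefore \eqref{k2} yields
\begin{equation}\label{k3}
\int wr\psi_x\le(1+Ca)A_1+C\sqrt{aA_1A_2}+\mathrm{Err}.
\end{equation}

It remains to treat $\int h\N$. Apply \eqref{id2} to the function $Y$ equal to $w(y-1)$ for $y\ge y_0$ and to $-way/y_0$ for $y\le y_0$. Then apply it to $Y=h_1\min(1,2y)$, noting that $|h_1|+|\partial_xh_1|\le Ca(w+\ell^{-2})$ by \eqref{loc}. We get
\begin{equation}\label{k4}
\int w\eta\N\ge-\frac12A_2-aA_1+\mathrm{Err},\qquad\Big|\int h_1\N\Big|\le Ca(A_1+A_2)+\mathrm{Err}.
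\end{equation}
Combining \eqref{k1}, \eqref{k3} and \eqref{k4}, we arrive at
\begin{equation}\label{Kin}
\mathrm{Kin}\ge\frac12A_1+\frac{1-3\nu}2A_2-C\sqrt{\alpha_0}\,(\e^2A_1+A_2)+\mathrm{Err}.
\end{equation}

\emph{Estimate of $\mathrm{Pot}$.}
We have $\|f'(\eta_x)\|\le C\e^{5/2}$ and $\|h_x-\nu w\eta_x-\vartheta w\xi_x\|\le C\ell^{-2}\e^{3/2}$. Integration by parts gives
\begin{multline*}
\mathrm{Pot}=\frac12\int w\eta^2+\beta\int w\big(f_0(\eta_x)+\nu\eta_xf'(\eta_x)\big)\\
+\vartheta b\int w\xi_x\eta_x+\vartheta\beta\int w\xi_x\big(f'(\eta_x)-\eta_x\big)+\mathrm{Err}.
\end{multline*}
By \eqref{loc}, the last integral is bounded in absolute value by $Ca\int wf(\eta_x)$. Since $\eta=\xi-\frac13\xi_{xx}$,
\[
\int w\xi_x\eta_x=\int w\Big(\xi_x^2+\frac13\xi_{xx}^2\Big)-\frac16\int w_{xx}\xi_x^2\ge\mathrm{Err}.
\]

Let $f_\lambda(p)=p^2/2$ for $|p|\le\lambda$ and $f_\lambda(p)=\lambda|p|-\lambda^2/2$ otherwise. For small $\lambda$ we claim that
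\[
f_0(p)+\nu pf'(p)\ge(1-\nu)f_\lambda(p)+\frac\nu2f(p).
\]
Indeed, $pf'(p)\ge f(p)$ for all $p$. If $p^2\le\nu$, then $f_0(p)\ge(1-\nu)p^2/2$. If $p^2\ge\nu$, then $\frac\nu2pf'(p)\ge\lambda|p|$. This proves the claim.

By Lemma \ref{lem:min}(1), each component $J$ of $Z$ has length at most one, and $\int_Jf_\lambda(\eta_x)\ge\lambda^2|J|/2$. The oscillation of $w$ on $J$ is at most $C\ell^{-2}$, and $\lambda^2|Z|\le C\e^5$. Hence $\int wf_\lambda(\eta_x)\ge\frac12\int w\ue_x^2+\mathrm{Err}$. Since $Ca\le\beta\nu/2$, we conclude that
\begin{equation}\label{Pot}
\mathrm{Pot}\ge\frac12\int w\eta^2+\frac{\beta(1-\nu)}2\int w\ue_x^2+\mathrm{Err}.
\end{equation}

\emph{Estimate of $\mathrm{Tr}$.}
We have $m_t=-\frac xtw$, and $|x/t|\le1-\gamma\e^2$ on $\operatorname{supp}w$. Also $\|w_t\|_{W^{1,\infty}}\le C\ell^{-2}$, so the second term of $\mathrm{Tr}$ is $\mathrm{Err}$ by \eqref{trace} and \eqref{size3}. For the first term, \eqref{id1} with $\Theta=m_t\theta$ gives
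\[
|\mathrm{Tr}|\le\frac{1-\gamma\e^2}2\Big(A_1+\int_\Omega w\theta_y^2\Big)+\frac{1-4\nu}2A_2+\frac1{2(1-4\nu)}\int_\Omega w\theta_x^2+\mathrm{Err}.
\]
Since $|\ue_x|^2=\e$ on $Z$, we have $\int w\rho\le C\e^2\int_Zw\le C\e\int w\ue_x^2$. Thus, by \eqref{theta} and \eqref{loc},
\[
\int_\Omega w\theta_y^2\le(1+2a)\int w\eta^2+C\e\int w\ue_x^2,\qquad\int_\Omega w\theta_x^2\le\frac{1+2a}3\int w\ue_x^2 .
\]

Adding these bounds to \eqref{Kin} and \eqref{Pot}, we find
\begin{align*}
\frac{dI}{dt}\ge{}&\Big(\frac\gamma2-C\sqrt{\alpha_0}\Big)\e^2A_1+\Big(\frac\nu2-C\sqrt{\alpha_0}\Big)A_2+\Big(\frac\gamma2-C\alpha_0\Big)\e^2\int w\eta^2\\
&+\frac12\Big(\beta(1-\nu)-\frac1{3(1-4\nu)}-C\e\Big)\int w\ue_x^2+\mathrm{Err}.
\end{align*}
By \eqref{nu}, all four coefficients are positive when $\alpha_0$ and $\e$ are small.
\end{proof}

\section{Stability of the collisions}\label{s:stab}

\subsection{Proof of Theorem \ref{thm:main}}
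Part (1) follows from Theorem \ref{thm:kdv} once $\delta$ is small in terms of $T$ and $\alpha$. For part (2) we may assume that $t_0\in\T$.

\smallskip\noindent\textbf{Step 1: The solution at the end of the collisions.}
Let $x_j^0=c_jt_0+s_jz_j^+/\e$, where $z_j^+$ is given by \eqref{multi}. We claim that
\begin{equation}\label{entry}
d(t_0,\bx^0)=o(1),\qquad\F(t_0)=\e^5(S+o(1)).
\end{equation}
Theorem \ref{thm:kdv} gives $\D(t_0)=o(\e^{5/2})$. With \eqref{multi}, this proves the first statement. Hence \eqref{B1} and \eqref{size} hold at $t_0$. By Lemma \ref{lem:min}(3) and \eqref{size2},
\[
\|\ue-\bar\eta\|_{H^1}=o(\e^{5/2}),\qquad\E=o(\e^5).
\]

If $v^\pm\ne0$, then $c=\pm1+O(\e^2)$ on $\{\pm x\ge t_0/2\}$. Outside this half-line, $V^\pm(t_0)$ and the corresponding terms of $\eta_{\bx^0}$ are smaller in $H^1$ than any power of $\e$, for fixed $T$. Consequently,
\[
\|c\bar\eta-\bar q\|+\|c\bar\eta_x-\bar q_x\|\le C_T\e^{7/2},\qquad\int(1-c^2)(\bar\eta-\eta_{\bx^0})^2=o(\e^5).
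\]
The first bound and \eqref{size3} give $\|u-c\nabla^\perp\theta\|=o(\e^{5/2})$. By the second bound, we may replace $\ue$ by $\eta_{\bx^0}$ in the integral in \eqref{exp}, with an error $o(\e^5)$. Since $c=c_j$ within distance $2L$ of $x_j^0$, the resulting term equals $\e^5(S+o(1))$. This proves \eqref{entry}.

In particular $t_0$ is admissible, and $\mu_j(t_0)=o(1)$ by Lemma \ref{lem:coer}. Let $t_1\in\T$ be such that every time in $[t_0,t_1]$ is admissible. We now improve \eqref{B1} and \eqref{B2} on this interval, with bounds independent of $t_1$.

\smallskip\noindent\textbf{Step 2: Refined estimates of the remainder and of the momenta.}
For $t\in[t_0,t_1]$, let $\Delta_j=I_j(t)-I_j(t_0)$ and $\Delta=\e^{-3}\sum_{j\ge2}|\Delta_j|$. Integrating Proposition \ref{prop:mono} in time, we get
\[
g_j\Delta_j\ge-\frac{C\e^4}{g_jt_0}\ge-\frac{C\e^5}T .
\]
Hence $g_j\Delta_j\ge\gamma\e^2|\Delta_j|-o(\e^5)$. By \eqref{F}, \eqref{entry} and the conservation of $H$ and $P$,
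\begin{equation}\label{Fup}
\e^{-5}\F(t)\le S-\gamma\Delta+o(1).
\end{equation}
The definition of $P_j$ gives $|\mu_j(t)|\le\Delta+o(1)$. It also gives
\[
\Delta\le C\sum_j|\mu_j(t)-\mu_j(t_0)|\le C\alpha_0+o(1).
\]
Let $\tx(t)$ be given by Lemma \ref{lem:coer}. From \eqref{coer} and \eqref{Fup},
\[
\kappa\,d(t,\tx(t))^2+\gamma\Delta\le C\Delta^2+o(1)\le C\alpha_0\Delta+o(1).
\]
We now fix $\alpha_0$ so small that $C\alpha_0\le\gamma/2$ and that Lemma \ref{lem:coer} and Proposition \ref{prop:mono} apply. Using also \eqref{Dd}, we obtain
\begin{equation}\label{better}
d(t,\tx(t))=o(1),\qquad\D(t;\eta_{\tx(t)},q_{\tx(t)})=o(\e^{3/2})\qquad\text{on }[t_0,t_1].
\end{equation}

\noindent\textbf{Step 3: Refined estimate of the positions.}
Let $t_0\le t\le t'\le\min(t_1,t+\e^{-3})$. We apply Proposition \ref{prop:kdv} from the initial time $t$, over one unit of KdV time, to the $N$ single solitons located at the points $\tilde x_j(t)$. Their $H^k$ norms are fixed. They stay at mutual distance at least $5L$, so $\mathcal J=o(\e^{3/2})$. With $\hat x_j=\tilde x_j(t)+c_j(t'-t)$, we get from \eqref{better} that $\|\eta(t')-\eta_{\hat\bx}\|=o(\e^{3/2})$. Using \eqref{better} at time $t'$, we deduce
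\[
\|\eta_{\tx(t')}-\eta_{\hat\bx}\|=o(\e^{3/2}).
\]
Both $\tilde x_j(t')$ and $\hat x_j$ lie within $2L(t')$ of $c_jt'$, and the points $c_jt'$ are at least $10L(t')$ apart. Restricting the norm to $\{|x-c_jt'|\le4L(t')\}$ isolates the $j$-th soliton. Hence
\[
|\tilde x_j(t')-\tilde x_j(t)-c_j(t'-t)|=o(\e^{-1}).
\]
The same comparison with $\bx^0$ shows that $|\tilde x_j(t_0)-c_jt_0|\le C/\e$. We can go from $t_0$ to $t$ in at most $\e^3t$ such steps, and $1/\e\le\e^2t/T$. Therefore
\begin{equation}\label{pos}
|\tilde x_j(t)-c_jt|=o(1)\,\e^2t\qquad\text{on }[t_0,t_1].
\end{equation}

\noindent\textbf{Step 4: Conclusion.}
Take $T$ large and then $\delta$ small. By \eqref{Fup}, \eqref{better} and \eqref{pos}, the inequalities \eqref{B1} and \eqref{B2} are strict at $t_1$, with $\bx=\tx(t_1)$. By continuity, they persist at slightly later times in $\T$. The set of admissible times is closed in $\T$, so every $t\ge t_0$ in $\T$ is admissible. Thus \eqref{better} and \eqref{pos} hold for all such $t$, and part (2) follows. \qed

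\subsection{Proof of Theorem \ref{thm:one}}
The estimate for $t\le t_0$ follows from Theorem \ref{thm:kdv}. Steps 2--4 above use only \eqref{entry} and $H\le C\e^3$, so it suffices to prove \eqref{entry}.

We first establish \eqref{size} at $t_0$. Let $B=\int f(\eta_x)$. We know that $\|\eta\|_\infty\le C\e^{3/2}$, so Lemma \ref{lem:min} gives $\int\rho\le C\e^{1/2}B$ and $\frac12\|\ue_x\|^2\le(1+\e)B$. By \eqref{id1} and \eqref{theta},
\[
H-P\ge\frac12\|\eta\|^2+\beta B-\frac12\int\Big(\frac{\ue^2+\frac13\ue_x^2}{1+\ue}+\rho\Big)\ge\frac b2B-C\e^3\|\eta\|_\infty .
\]
With \eqref{sup} and the hypothesis on $H-P$, this yields $B\le C\e^5+C\e^{15/4}B^{1/4}$. Hence $B\le C\e^5$, and \eqref{size} follows from \eqref{sup}.

At time $t_0$, let $v(X)=\e^{-2}\ue(X/\e)$ and $\bar v(X)=\e^{-2}\bar\eta(X/\e)$. The function $\bar v$ is a translate of $v^+(T)$. By Theorem \ref{thm:kdv}, $\|v-\bar v\|\le C_T\delta$. Since $v$ is bounded in $H^1$, an integration by parts gives
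\[
E(v)-E(\bar v)=\frac b2\|v_X-\bar v_X\|^2+o(1).
\]
Lemma \ref{lem:exp} for $H-P$ and the hypothesis now imply
\[
\frac b2\|v_X-\bar v_X\|^2+\e^{-5}\Big(\beta\E+\frac12\|u-\nabla^\perp\theta\|^2\Big)=o(1).
\]
By Lemma \ref{lem:min}(3) and \eqref{multi}, $d(t_0,\bx^0)=o(1)$. Since $v^-=0$, we have $c=1+O(\e^2)$ on the whole line. Hence $\|u-c\nabla^\perp\theta\|=o(\e^{5/2})$, and \eqref{exp} gives $\F(t_0)=\e^5(S+o(1))$. This is \eqref{entry}. \qed

\end{document}
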